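# Seymour's self-minor conjecture for graphs with countably many ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countably infinite graph with countably many ends, and more generally every countable graph with an isolated end, is a proper minor of itself. We also prove Andreae's ubiquity conjecture for all graphs with finitely many ends. Both results follow from a self-similarity theorem for one-ended graphs with no infinite clique minor. Finally, we show that Seymour's conjecture in full is equivalent to Thomas' conjecture that the countable graphs are well-quasi-ordered, and also to their being better-quasi-ordered.

## 1. Introduction

Three central conjectures on minors of infinite graphs are the following.

- **Seymour's self-minor conjecture** (see [7, 12]). Every countably infinite graph is a proper minor of itself.
- **Thomas' conjecture** [18]. The countable graphs are well-quasi-ordered (WQO) by the minor relation $\preceq$.
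- **Andreae's conjecture** [1]. Every connected locally finite graph $G$ is *ubiquitous*: a graph containing $n$ disjoint $G$-minors for every $n$ contains infinitely many.

**Previous results.** The first two statements fail for uncountable graphs (Oporowski [12], Thomas [17]). Seymour's conjecture is known for trees (Pott [13]). Georgakopoulos [10] recently proved it for rayless graphs, that is, graphs with no ends. He also showed that Thomas' conjecture for rayless graphs is equivalent to the finite graphs being better-quasi-ordered (BQO), strengthening a remark of Robertson, Seymour and Thomas [16].

Extending work of Andreae [2], Bowler, Elbracht, Erde, Gollin, Heuer, Pitz and Teegen [5] constructed self-minors, and deduced ubiquity, for connected locally finite graphs that have finite tree-width, or have finitely many ends *all of finite degree*. For ends of infinite degree they proved ubiquity in special cases [4]: graphs with nowhere-linear end structure, and connected minors of the half-grid. Connectedness is needed in Andreae's conjecture [6].

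**New results.** An end is *isolated* if some finite vertex set separates it from all other ends.

**Theorem 1.** *Let $G$ be an infinite graph that is countable or has no $K_\omega$ minor. If $G$ has no end, or has an isolated end, then $G$ is a proper minor of itself. In particular, Seymour's conjecture holds for all graphs with fewer than $2^{\aleph_0}$ ends.*

**Theorem 2.** *Every connected locally finite graph with finitely many ends is ubiquitous.*

We do not settle the three conjectures in general, nor whether the finite graphs are BQO. We do show that the case of Seymour's conjecture left open by Theorem 1 is exactly as hard as Thomas' conjecture.

**Theorem 3.** *The following are equivalent.*

1. *Every countably infinite graph is a proper minor of itself.*
2. *Every countably infinite graph has a minor model in itself other than the identity.*
3. *The countable graphs contain no infinite antichain.*
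4. *The countable graphs contain no infinite strictly descending chain.*
5. *The countable graphs are WQO.*
6. *The countable graphs are BQO.*

In particular, Seymour's conjecture implies that the finite graphs are BQO.

Theorems 1 and 2 follow from the next theorem, which occupies most of the paper. Here and below, *one-ended* means connected, locally finite and with exactly one end.

**Theorem 4.** *Let $H$ be a one-ended graph with no $K_\omega$ minor, whose vertices are coloured with finitely many colours. There are separations $(A_n,B_n)$ of $H$, $n\ge0$, with separators $S_n=A_n\cap B_n$, such that:*

1. *each $A_n$ is finite, $A_n\cap B_{n+1}=\emptyset$, and $\bigcup_n A_n=V(H)$;*
2. *$H[B_n\cap A_{n+1}]$ contains $|S_n|$ disjoint $S_n$–$S_{n+1}$ paths, whose concatenations give, for each $s\in S_m$, a ray $P_s$ from $s$ meeting each $S_n$ with $n\ge m$ exactly once;*
3. *for all $m\le n$ there is a colour-preserving model of $H[B_m]$ in $H[B_n]$ in which the branch set of each $s\in S_m$ contains the vertex of $P_s$ in $S_n$ and at least one other vertex.*

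For an end of finite degree the separators have bounded size, and the Graph Minor Theorem applies directly, as in [5]. For an end of infinite degree they are unbounded, and finite graphs with unboundedly many roots are not WQO. We split such a graph into finite parts with boundedly many roots, arranged in the plane and along a linked vortex. We then send these parts to far-away copies one at a time and reconnect them.

## 2. Tools

Graphs are simple, and undefined terms follow [7]. A *model* of $G$ in $G'$ is a family of disjoint nonempty connected *branch sets* $M(v)$, with an $M(u)$–$M(v)$ edge for each edge $uv$ of $G$. It is *colour-preserving* if each $M(v)$ contains a vertex of the colour of $v$. A model of $G$ in itself is *proper* unless it is given by an automorphism.

A *rooted graph* is a finite coloured graph with a list of roots, repetitions allowed. We write $D\preceq D'$ if the two lists have the same length and pattern of repetitions, and some colour-preserving model puts each root of $D'$ in the branch set of the corresponding root of $D$. The labelled Graph Minor Theorem [15] gives the following.

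**Graph Minor Theorem.** *Rooted graphs with a fixed finite colour set and boundedly many roots are WQO.*

A one-ended graph is *thick* if it has infinitely many disjoint rays. Otherwise it is *thin*, and by a theorem of Halin the number of disjoint rays is bounded. A finite set $S$ is *linked to infinity* if $|S|$ disjoint rays start in $S$. In a locally finite graph, Menger's theorem and compactness show that this fails only if fewer than $|S|$ vertices meet all rays from $S$.

**Lemma 2.1.** *In a thick one-ended graph, for every $m$, each vertex lies in only finitely many finite connected sets $Y$ with $|N(Y)|\le m$.*

*Proof.* Otherwise a sequence of distinct such sets $Y_i$ converges pointwise to a set $Y$. Then $Y$ is infinite and $|N(Y)|\le m$, so $Y$ is cofinite. Take $m+1$ disjoint rays starting in $Y$. For large $i$ they all start in $Y_i$, so they all meet $N(Y_i)$, a contradiction. ∎

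**Lemma 2.2.** *In a one-ended graph $H$, every finite set lies in a finite connected set $Y$ such that $S=N(Y)$ is linked to infinity in $H[S\cup C]$, where $C$ is the infinite component of $H-S$.*

*Proof.* Choose $Y$ containing the given set with $|N(Y)|$ least. If a smaller set $Z$ met all rays from $S$ in $H-Y$, the component of $H-Z$ containing $Y$ would be a better choice. So $S$ is linked to infinity, and the linking rays lie in $S\cup C$. ∎

**Lemma 2.3** ([3, Lemma 4.3]). *Let $P_1,\dots,P_k$ and $P'_1,\dots,P'_k$ be two families of disjoint rays in the same end, and let $X$ be finite. There are $k$ disjoint rays such that the $i$-th begins with an initial segment of $P_i$ containing $P_i\cap X$, then avoids $X$, and ends with a tail of some $P'_j$.*

**Tubes.** Consider a path-decomposition into finite *bags* $D_1,D_2,\dots$, with each vertex in finitely many bags. Suppose that a set $T_0\subseteq D_1$ and the sets $T_i=D_i\cap D_{i+1}$ all have the same size, and that $D_i$ contains that many disjoint $T_{i-1}$–$T_i$ paths. We call this a *tube*, and the $T_i$ its *gates*. The paths combine into disjoint rays, the *strands*.

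Number the strands, and root $D_i$ at $T_{i-1}$ and $T_i$, each listed in strand order. Call $D_i$ *recurrent* if $D_i\preceq D_j$ for infinitely many $j$. All but finitely many bags are recurrent, since otherwise the non-recurrent bags would contain an infinite increasing sequence.

This allows the following **bag step** in the construction of a model. Suppose the branch sets of the vertices of $T_{i-1}$ have reached some gate, each on its own strand, and nothing beyond that gate is used. If $D_i$ is recurrent, extend these branch sets along the strands to an arbitrarily distant bag $D_j\succeq D_i$, and add the rooted model of $D_i$ in $D_j$. Now the branch sets of $T_i$ have reached $T_j$.

**Proof of Theorem 4 when $H$ is thin** (cf. [5]). Let $d$ be the maximum number of disjoint rays. Apply Lemma 2.2 to rapidly growing finite sets that contain the first vertices of $d$ such rays. This gives separations $(V(H)\setminus C,\,S\cup C)$ of order exactly $d$ satisfying (1) and (2). The graphs between consecutive separators form a tube. Discard finitely many separations so that all bags are recurrent. Repeated bag steps give (3). ∎

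## 3. Linking a vortex

Drawings in this section are polygonal and *locally finite*: each bounded set meets only finitely many vertices and edges.

Finitely many disjoint rays in such a plane drawing have a clockwise cyclic order, namely the order in which they last leave a large disc. In a half-plane this is a linear order, from left to right. Outside the disc, two of the rays bound *sectors*. In a half-plane we only use the sector between them. A *rung* of a sector is a path through it joining its two rays.

A *layout* of a thick one-ended graph $J$ is an edge-disjoint decomposition $J=J_0\cup J_1$, with a drawing and a constant $k$, such that:

- $J_0$ is drawn without crossings in the half-plane $y\ge0$;
- $J_1$ is drawn, with crossings allowed, in the strip $-1\le y\le0$;
- the drawing meets the $x$-axis exactly in $V(J_0)\cap V(J_1)$;
- for each vertical line through no vertex, $k$ vertices cover the edges of $J_1$ whose ends are on opposite sides of it.

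Suppose $J_0$ is drawn as required, with its axis vertices $u_i$ at positions $i$. Suppose $J_1$ has a path-decomposition into finite bags $X_i\ni u_i$, of bounded adhesion, with each vertex in finitely many bags. Then we obtain a layout by placing each other vertex of $J_1$ below the index of one of its bags.

**Lemma 3.1.** *In a layout, $J_0$ contains infinitely many disjoint rays, and the sector between any two disjoint rays of $J_0$ has infinitely many disjoint rungs.*

*Proof.* Consider $m$ disjoint rays of $J$ that start in $J_1$ and meet it infinitely often. Choose $t$ so that they start at abscissae in $(-t,t)$. An *arch* is a subpath of one of them that lies in $J_0$ and has exactly its ends on the axis.

If some arch spans $[-t,t]$, let $a<b$ be its ends. Otherwise let $[a,b]$ be the least interval containing $[-t,t]$ and the ends of the finitely many arches with an end in $[-t,t]$. Arches do not cross, so in both cases an arch with exactly one end in $[a,b]$ has that end at $a$ or $b$. Hence each of the rays contains one of these two points, or an edge of $J_1$ leaving the strip $a\le x\le b$. Thus $m\le2k+2$. Since $J$ is thick, the first assertion follows.

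For the second, close off the sector by an arc, and join this arc to the line $y=-2$ by another arc avoiding the sector. These arcs meet finitely many edges. Any path between the tails of the two rays that avoids those edges, and has no inner vertex on the tails, is a rung. As $J$ is one-ended, there are infinitely many disjoint such paths. ∎

The *inside* of a double ray in $J_0$ is the component of its complement that misses the lower half-plane. The next proposition is an infinite analogue of the linked vortices of [8, 14].

**Proposition 3.2.** *In a layout there are double rays $R_q\subseteq J_0$, for $q\ge2k+1$, that avoid the axis, have $R_{q+1}$ inside $R_q$, and satisfy the following. Write $R_q=\dots r_{-1}r_0r_1\dots$, and obtain $L$ from $J$ by deleting everything inside $R_q$. Then $L$ has a path-decomposition $(D_i)_{i\in\mathbb Z}$ into finite bags, with each vertex in finitely many bags, such that:*

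- *$D_i$ meets $R_q$ exactly in $r_{i-1}$ and $r_i$;*
- *each $T_i=D_i\cap D_{i+1}$ has size $q+1$;*
- *$D_i$ contains $q+1$ disjoint $T_{i-1}$–$T_i$ paths, one of which is the edge $r_{i-1}r_i$.*

*Proof.* A *face* is a component of the open upper half-plane minus $J_0$. It is *low* if it borders a segment of the axis. For a curve $\gamma$ in general position from the line $y=-2$ to a face, let $C(\gamma)$ be the set of edges it crosses an odd number of times. Define

$$\delta(f)=\min\{|Z| : Z\subseteq V(J)\text{ covers }C(\gamma)\text{ for some }\gamma\text{ ending in }f\}.$$

We use three facts.

**(a)** Splicing a closed curve into $\gamma$, along an arc traversed twice, changes $C(\gamma)$ by the edges that the closed curve crosses oddly. These form the edge cut $\partial W$, where $W$ is the finite set of vertices of odd winding number. Every finite $W$ occurs. So the sets $C(\gamma')$ for curves ending in the same face as $\gamma$ are exactly the sets $C(\gamma)\triangle\partial W$ with $W$ finite.

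**(b)** Low faces have $\delta\le k$. If $Z$ covers $C(\gamma)$ and $\gamma$ ends in a face at a vertex $v$, then every face at $v$ has $\delta\le|Z\cup\{v\}|$.

**(c)** If $\gamma$ ends inside a double ray of $J_0$, then $C(\gamma)$ contains an edge of that double ray.

Fix $q\ge2k+1$, and call a face *deep* if $\delta>q$.

**Step 1. If $f$ is not deep and $Z$ attains $\delta(f)$, then no vertex of $Z$ is on a deep face.**

Suppose $r\in Z$ is on a deep face. By (b), $r$ is not on the axis, so all its edges lie in $J_0$. Among the curves $\gamma$ ending in $f$ with $C(\gamma)$ covered by $Z$, choose one with the fewest edges of $C(\gamma)$ not covered by $Z-r$. There is such an edge $e$, and it is incident with $r$.

Consider the duals of the edges in $C(\gamma)\cap E(J_0)$. In this finite dual graph, only $f$ and the low faces can have odd degree. So the dual edge $e^*$ lies on a cycle, on a path starting at $f$, or on a path between low faces.

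In the first case, splicing in the cycle removes $e$ and adds nothing, contrary to the choice of $\gamma$.

In the second case, extend $\gamma$ along the path up to $e$. This only removes edges from $C(\gamma)$. By (b), all faces at $r$ have $\delta\le|Z|\le q$, a contradiction.

In the third case, suppose some $z\in Z-r$ is incident with edges crossed by the path on both sides of $e^*$. Close the subpath between these edges by an arc around $z$, and splice it in. This removes $e$ and adds only edges at $z$, again contrary to the choice of $\gamma$. So the edges crossed on one side of $e^*$ are covered by $r$ and at most $(q-1)/2$ other vertices. Following that side from its low face, we see that all faces at $r$ have $\delta\le k+1+(q-1)/2\le q$. This is a contradiction.

**Step 2. The double ray.**

By Lemma 3.1, choose disjoint rays $P_1,P_2,\dots$ in $J_0$ in monotone order. For $j\ge q+2$ and $1\le i\le q+1$, join tails of $P_{j-i}$ and $P_{j+1+i}$ by a rung, treating the outermost pair first. This gives $q+1$ disjoint double rays. All sufficiently distant points of $P_j$, of $P_{j+1}$ and of the sector between them are inside each of these. By (c), there is therefore a connected graph $K$ that contains tails of all $P_j$ with $j\ge q+2$ and whose vertices lie only on deep faces.

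The edges between a deep and a non-deep face form a locally finite graph with all degrees even. It is an edge-disjoint union of cycles and double rays, all disjoint from $K$. A curve from $y=-2$ to $K$ crosses one of these oddly. That one is not a cycle, since $K$ is unbounded. So it is a double ray $R=R_q$ with $K$ inside.

Every vertex of $R$ is on a deep face, so $R$ avoids the axis. By Step 1 and (c), all faces inside $R$ are deep. By (b), all faces at vertices of $R_q$ have $\delta\le q+1$. Hence $R_q$ neither meets $R_{q+1}$ nor lies inside it. Their insides intersect, so $R_{q+1}$ is inside $R_q$.

**Step 3. Separations of order $q$.**

Let $e_i=r_ir_{i+1}$, and let $f_i$ be the face at $e_i$ outside $R$. This face is not deep. Take an arc $\beta_i$ from $y=-2$ to $e_i$ through the strip between that line and $R$. Let $\Lambda_i$ be the set of vertices of $L$ on the same side of $\beta_i$ as $r_i$. Any two of the sets $\Lambda_i$ differ finitely.

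An *$i$-separation* is a separation $(A,B)$ of $L-e_i$ such that:

- $A$ and $B$ differ finitely from $\Lambda_i$ and its complement, respectively;
- $r_j\notin B$ for $j\le i$, and $r_j\notin A$ for $j>i$.

Let $\gamma$ and $Z$ attain $\delta(f_i)$, and write $C(\gamma)=C(\beta_i)\triangle\partial W$. By Step 1, $Z$ misses $R$. So $\partial W$ contains no edge of $R$, and $W$ misses $R$. The edges of $L-e_i$ leaving $\Lambda_i\triangle(W\cap V(L))$ are covered by $Z$. This gives an $i$-separation of order at most $q$.

Conversely, $r_{i+1}$ is on a deep face, so (a) and (b) give:

> $(*)$ If $\Lambda\subseteq V(L)$ differs from $\Lambda_i$ by a finite set missing $R$, and $Z$ covers the edges of $L-e_i$ leaving $\Lambda$, then $|Z\cup\{r_{i+1}\}|\ge q+1$.

Thus the least order of an $i$-separation is $q$.

Let $(A,B)$ be an $i$-separation and $(A',B')$ an $(i+1)$-separation, both of order $q$. Then $(A\cap A',B\cup B')$ is an $i$-separation and $(A\cup A',B\cap B')$ is an $(i+1)$-separation. Their orders sum to $2q$, so both equal $q$. Working outwards from $i=0$, we can therefore choose $i$-separations $(A^i,B^i)$ of order $q$ with $A^i\subseteq A^{i+1}$ and $B^i\supseteq B^{i+1}$. Put $Z_i=A^i\cap B^i$.

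**Step 4. The bags.**

Let $W=\bigcap_iB^i$. It misses $R$. A vertex of $W$ with a neighbour outside $W$ lies in $Z_i$ for all large $i$. So there are at most $q$ such vertices, and $W$ is finite because $J$ is one-ended. If $W\ne\emptyset$, there is at least one such vertex. For large $i$, the pair $(A^i\cup W,B^i\setminus W)$ is then an $i$-separation of order less than $q$. Hence $W=\emptyset$. Likewise $\bigcap_iA^i=\emptyset$.

So the finite sets $D_{i+1}=(B^i\cap A^{i+1})\cup\{r_i\}$ form a path-decomposition of $L$, with each vertex in finitely many bags and with $T_i=Z_i\cup\{r_i\}$.

Suppose a set $Z$ of fewer than $q$ vertices separates $Z_i$ from $Z_{i+1}$ in $L[D_{i+1}]-R$. Let $\Lambda$ consist of $A^i\setminus B^i$ and the vertices reachable from $Z_i\setminus Z$ in $L[D_{i+1}]-R-Z$. The edges of $L-e_i$ leaving $\Lambda$ are covered by $Z\cup\{r_{i+1}\}$, contrary to $(*)$. Menger's theorem now gives the required paths. ∎

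## 4. The structure of a thick end

We use the following theorem of Diestel and Thomas [9, Theorem 3.2].

**Structure theorem.** *A graph with no $K_\omega$ minor has a tree-decomposition with finite adhesion sets, whose sizes have finite lower limit along every ray of the tree, and whose torsos have the following form. After deleting finitely many vertices, the torso is $J_0\cup J_1$, where $J_0$ is embedded in a closed disc and meets its boundary exactly in $U=V(J_0)\cap V(J_1)$. The graph $J_1$ has a linear decomposition $(X_u)_{u\in U}$, ordered along the boundary, with $u\in X_u$ and with bags of bounded size.*

Let $H$ be thick and one-ended. Suppose $V\subseteq V(H)$ and all components of $H-V$ are finite. We call these components *pieces*. The *torso* on $V$ is obtained from $H[V]$ by making the neighbourhood of each piece a clique. It is again thick and one-ended.

A *pocket* is a finite connected set with at most two neighbours. To *trim* $H$ is to delete a finite set and keep the infinite component.

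**Proposition 4.1.** *Let $H$ be thick and one-ended, with no $K_\omega$ minor. After trimming, $H$ has a torso $J$ of one of two kinds.*

- ***Plane case.*** *$J=J_0$ has a locally finite plane drawing with infinitely many disjoint cycles around the origin.*
- ***Half-plane case.*** *$J=J_0\cup J_1$ has a layout.*

*In both cases every triangle of $J_0$ bounds a face, the neighbourhood of every piece is a clique of $J_0$ with at most three vertices, and only finitely many vertices of $J_0$ lie in pockets of $J$.*

*Proof.* **Step 1. Pockets.** By Lemma 2.1, every pocket lies in a maximal one. Suppose two pockets intersect or are adjacent, and neither contains the other. Then each contains a neighbour of the other, so their union is a pocket. The maximal pockets are therefore the pieces of a torso $H'$, and $H'$ is a minor of $H$.

Apply the structure theorem to $H'$, and orient each edge of the tree towards its infinite side. Along a directed ray the finite sides would exhaust $H'$. By thickness, the adhesion would then tend to infinity. So there is a sink. Let $V$ be its bag. The torso $J$ of $H$ on $V$ is a subgraph of the torso given by the theorem.

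No vertex of $V$ lies in a pocket of $H$. After any trimming only finitely many do, by Lemma 2.1. A pocket of a torso extends to a pocket of $H$ by adding the adjacent pieces. The final $J_0$ will have its vertices in $V$, so the assertion about pockets will hold.

Trim away the deleted set of the structure theorem. We now have $J=J_0\cup J_1$, with bags of size at most $k$. We keep the points of $U$ as indices even when their vertices are trimmed.

**Step 2. The order of $U$.** Assume $U$ is infinite. Suppose both arcs between some $u,u'\in U$ contain infinitely many points of $U$. As $J$ is one-ended, infinitely many disjoint paths join these two infinite sets. Almost all avoid $X_u\cup X_{u'}$, and so lie in $J_0$. Choose such paths $P_1,P_2,\dots$ in monotone order across the disc.

Each $P_n$, together with the bags at its ends, separates $J$. The side containing the later paths is infinite, so the other side is finite. Let $N$ be the union of these finite sides. A vertex of $N$ with a neighbour outside $N$ lies in an end bag of $P_n$ for all large $n$. There are at most $2k$ such vertices, so $N$ is cofinite. It follows that only finitely many points of $U$ lie beyond all the $P_n$. Discard these points and trim away their bags.

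Now $U$ is an increasing union of finite arcs. The same is true if no pair $u,u'$ as above exists. So we can index $U$, in its order around the circle, by $\mathbb N$ or $\mathbb Z$. Trim away the at most $2k$ vertices that lie in infinitely many bags. The bags now form a path-decomposition of $J_1$ with each vertex in finitely many bags.

**Step 3. The drawing.** A one-ended plane graph can be redrawn locally finitely with the same rotation system. Indeed, glue a disc into each closed facial walk and a half-plane into each infinite one. The result is a one-ended surface of genus zero, hence the plane.

If $U$ is infinite, add edges between its consecutive points, drawn outside the disc. The enlarged $J_0$ is connected. It is one-ended, since a finite set separating it into two infinite parts, together with the bags at its points of $U$, would do the same to $J$. Redraw it locally finitely. The outer sides of the new edges lie on one unbounded face. Draw a line through this face, going to infinity in both directions and touching the graph exactly at the points of $U$. Taking this line as the axis gives a layout of $J$.

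If $U$ is finite, trim away $J_1$ and redraw $J$. If infinitely many disjoint cycles surround the origin, we are in the plane case. Otherwise trim away a finite set meeting all such cycles. There is now an unbounded face. Removing a thin open neighbourhood of an arc to infinity in that face leaves a closed half-plane, and so gives a layout with $J_1$ empty.

**Step 4. Triangles.** The interiors of the triangles of $J_0$ are nested or disjoint. By Lemma 2.1 and local finiteness, each vertex is inside only finitely many triangles. Remove from $V$ all vertices inside triangles of $J_0$. Each new piece is finite and has its neighbourhood in a maximal triangle. So the new torso is a subgraph of the old one. Every triangle of $J_0$ now bounds a face, and hence $J_0$ contains no $K_4$. This completes the plane case.

**Step 5. Pieces at the vortex.** In the half-plane case take $R=R_q$ and $L$ from Proposition 3.2. Let $O$ consist of $R$ and everything inside it. Then:

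> $(**)$ Every clique of $J$ is a subgraph of $L$ or of $O$.

Indeed, $R$ has no chord in $L$. So a counterexample would contain a chord inside $R$ and a vertex outside $R$. These would form a triangle of $J_0$ that does not bound a face.

Add to $V$ every piece whose neighbourhood is a clique of $L$, and put it in a bag of $L$ containing that clique. The bags stay finite, and the adhesion sets are unchanged. Take $R$ as the new axis, pushing its surviving edges slightly inside. This gives a layout of the new torso. By $(**)$, the neighbourhood of each remaining piece is a clique of the new $J_0$. ∎

## 5. Proof of Theorem 4 when $H$ is thick

We may trim $H$, since the deleted vertices can be added to every $A_n$ after discarding finitely many separations. Take $J$ from Proposition 4.1. In both cases, sectors between disjoint rays of $J_0$ have infinitely many disjoint rungs. In the plane case the rungs are subpaths of the cycles around the origin.

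### 5.1 Cells and bags

For a clique $\sigma$ of $J_0$, let $H_\sigma$ be the subgraph of $H$ induced by $\sigma$ and all pieces with neighbourhood exactly $\sigma$. Root it at $\sigma$, listed clockwise if $|\sigma|=3$. Say that $\tau$ *dominates* $\sigma$ if $H_\sigma\preceq H_\tau$.

**In the plane case**, put $O=J$ and call its cliques *cells*. A cell is *generic* if infinitely many cells dominate it. By the Graph Minor Theorem, all but finitely many cells are generic.

**In the half-plane case**, apply Proposition 3.2 to the final layout. Call $\sigma$ *generic* if, for every $q$, a clique inside $R_q$ dominates it.

For some $q$, all cliques on or inside $R_q$ are generic. Otherwise choose a non-generic one for each $q$. These contain an infinite increasing subsequence, whose first term is generic, a contradiction.

Fix such a $q$, put $R=R_q$, and define $L$ and $O$ as before. Statement $(**)$ holds again. The *cells* are the cliques of $O$ that are not subgraphs of $R$. Assign each piece whose neighbourhood is a clique of $L$ to one bag containing that clique.

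The two halves of $L$ are tubes in $J$, and each has a tail of $R$ as a strand. When comparing or embedding bags, we use the subgraph of $H$ induced by the bag and its pieces. All but finitely many bags of each tube are recurrent.

In both cases $O$ is thick, and the rungs show that it is one-ended.

### 5.2 The separations

Apply Lemma 2.2 in $O$ to obtain $Y$, $S=N(Y)$ and $C$. Choose $Y$ so large that $|S|\ge3$ and all cells in $S\cup C$ are generic.

In the half-plane case, also let $Y$ contain a long segment of $R$, and let $r_a$ and $r_b$ be the first and last vertices of $R$ in $S$. The segment should be long enough that the bags beyond $T_a$ and $T_b$ are recurrent and form two disjoint, non-adjacent tubes.

Join the tails of $R$ at $r_a$ and $r_b$ by a path through $Y$, obtaining a double ray $Q$. Since $S$ is linked to infinity, $O[S\cup C]$ lies on or inside $Q$. The linking rays from $r_a$ and $r_b$ separate the other linking rays from the two tails of $R$. So we may take these two linking rays to be those tails.

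In both cases, let $B$ consist of $S\cup C$ and the pieces of its cells. In the half-plane case add the bags beyond $T_a$ and $T_b$, with their pieces. Then $B$ is the cofinite side of a separation of $H$, with separator $S$ or $S\cup T_a\cup T_b$ respectively.

Rapidly growing choices of $Y$ give separations satisfying (1). The linking rays and the strands give the paths in (2), once edges of $J$ missing from $H$ are replaced by paths through pieces. These paths stay disjoint, because two disjoint edges cannot lie in the neighbourhood of one piece.

Fix $m\le n$. It remains to construct the model in (3). We first allow branch sets to be connected by edges of $J$, and repair this at the end.

### 5.3 Sweeping the graph to be embedded

Let $Y,S,C$ belong to the $m$-th separation. Contract a spanning tree of $Y$ to a point $o$, and keep one edge from $o$ to each vertex of $S$. Form a plane graph $I$ from:

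- the vertices of $S\cup C$, and $o$ with these edges;
- a node for each cell in $S\cup C$, joined to the vertices of that cell;
- in the half-plane case, the two tails of $R$.

The node of a triangle is drawn in its face, that of an edge on the edge, and that of a vertex next to the vertex. Each edge of $I$ outside $R$ has exactly one end in $S\cup C$, called its *owner*.

Choose coordinates with $o$ at the origin. In the half-plane case let the contracted $Q$ be the $x$-axis. Bend the edges so that they leave each cell node in the direction of increasing radius. Now sweep $I$ by circles about $o$, with the drawing in general position.

The points of $I$ on the current circle are the *tokens*. They are ordered cyclically in the plane case and linearly in the half-plane case. Each token has the owner of its edge. A token on $R$ is owned by the last vertex it passed. In the half-plane case the first and last tokens are the *boundary tokens*.

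Initially there is one token for each vertex of $S$. The list then changes by a sequence of events, finitely many within each radius, of three types.

- **Join.** A block of consecutive tokens is replaced by another block, all with the same owner. Either block may be empty. This happens at a vertex of $S\cup C$, or at a local extremum of the radius along an edge. At a vertex of $R$, both blocks include the boundary token.
- **Bag.** A boundary token traverses an edge of $R$, and so changes its owner.
- **Cell.** At the node of $\sigma$, there appear $|\sigma|$ consecutive tokens. Their owners are the roots of $H_\sigma$, in a cyclic shift of their given order.

### 5.4 Copying the events into $B_n$

At each stage only finitely many vertices are *used*, and we regard all of $A_n$ as used. To each token we assign a ray of $O$ that starts in the partial branch set of its owner and is otherwise unused. These rays are disjoint and have the same order as the tokens.

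The boundary tokens always have tails of $R$. In each tube, the branch sets of the current gate have reached a common gate along their own strands, as required for a bag step. Whenever a boundary token advances along $R$, we advance the other strands with it.

Initially each $s\in S_m$ is represented by the vertex of $P_s$ in $S_n$, and its ray is the linking ray or strand from that vertex. The order is correct: together with the paths leading to them, the token rays are disjoint rays from $S$ avoiding $Y$, so they have the order of the edges at $o$.

**Moving tokens.** Take a finite family of disjoint rays in $O$, with more rays than there are tokens. In the half-plane case let its first and last members be the tails of $R$. We claim that the tokens can be moved onto tails of these rays according to any order-preserving injection that keeps the boundary tokens on $R$.

Apply Lemma 2.3 with $X$ containing the used vertices and all edges meeting a large disc. In the half-plane case apply it to the non-boundary tokens in $O-R$, where the rungs show that all rays are in one end. The last exits from the disc are unchanged, so the order is preserved. This proves the claim in the half-plane case.

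In the plane case the result may differ from the desired one by a rotation. There is a vacant ray, and a token can cross by a distant rung to a vacant neighbouring ray. Repeating this produces any rotation. The finite paths traversed are added to the owners' branch sets.

**Copying a join.** Move the tokens so that the rays of the old block, together with enough vacant rays for the new block, are consecutive. Connect these rays by distant rungs. Add the rungs and suitable finite segments of the rays to the owner's branch set. Keep the tails needed for the new block.

**Copying a bag event.** Perform a bag step for the bag containing the edge of $R$ just traversed.

**Copying a cell event.** Let $\sigma$ be the cell. First use two joins to create two nested pairs of auxiliary tokens $d_1,d_2,d_2',d_1'$ at the place where the new tokens are to appear. Each pair $d_i,d'_i$ is joined by a path that does not yet belong to any branch set. Let $t$ be the total number of tokens.

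We claim that there are disjoint double rays $Q_1,\dots,Q_{t+3}$ in $O$, each with a side called its inside, such that:

- $Q_{i+1}$ is inside $Q_i$;
- inside $Q_{t+3}$ there are infinitely many disjoint rays and infinitely many cells dominating $\sigma$.

In the half-plane case take $Q_i=R_{q+i}$. In the plane case take disjoint rays $P_1,P_2,\dots$ in monotone cyclic order, and put $N=t+3$. Use rungs to pair $P_1,\dots,P_{2N}$ into $N$ nested double rays. Take as their insides the sides containing the tails of the remaining rays. Do the same with $P_{2N+2},\dots,P_{4N+1}$. All but finitely many cells lie inside the whole of one of these two families. Since $\sigma$ is generic, one of the families proves the claim.

Move the non-boundary tokens onto tails of $Q_1,\dots,Q_{t+1}$, so that the inside of $Q_{t+1}$ lies between $d_2$ and $d_2'$. Let $F$ be the finite set now used. Let $O'$ consist of $Q_{t+2}$ and the part of $O$ inside it. This graph is thick and one-ended, and it avoids the rays of all tokens.

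All but finitely many cells $\tau$ inside $Q_{t+3}$ are linked to infinity in $O'-F$. To see this, let $\tau$ avoid $F$ and not be so linked. Some vertex of $\tau$ lies in a finite connected set $W$ with at most two neighbours in $O'-F$. By Lemma 2.1, apart from finitely many $\tau$, the set $W$ has no neighbour in $F\cap V(O')$. A finite set has at least two neighbours on each double ray it meets, so $W$ cannot meet both $Q_{t+3}$ and $Q_{t+2}$. Hence it lies inside $Q_{t+2}$ and is a pocket of $J$. Only finitely many vertices of $J_0$ lie in pockets.

Choose a cell $\tau$ that dominates $\sigma$ and is linked to infinity in $O'-F$. Add the rooted model of $H_\sigma$ in $H_\tau$ to our model. The linking rays give new tokens between $d_2$ and $d_2'$.

By planarity, their order is a cyclic shift of the required order. To shift it once, join the first new token to $d_2$ and end both. Then $d_2'$ serves as the last new token, with the same owner. Use $d_1,d_1'$ to shift again if necessary, and discard any unused auxiliary pair. As $|\sigma|\le3$, this gives the required order.

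### 5.5 The resulting model

Copy all the events. Every vertex and edge of $H[B_m]$ lies in an embedded graph $H_\sigma$ or an embedded bag. So all edges and colours are represented.

The branch sets are disjoint by construction. For $v\in S\cup C$, the paths and joins of the tokens owned by $v$ copy the star of $I$ at $v$, and so connect all parts of its branch set. For a vertex in several bags, its strand connects the parts.

Finally, suppose a connecting path uses an edge $xy$ of $J$ that is not in $H$. Choose a piece $K$ adjacent to both $x$ and $y$, and add $K$ to that branch set. The edge has an end outside $A_n$, so $K\subseteq B_n$. No connecting edge has both ends in a cell or bag that received a model, so $K$ was not used by such a model. No two branch sets need $K$, since $|N(K)|\le3$.

This gives a model in $H[B_n]$. By first advancing along the initial rays and strands, we ensure that each $s\in S_m$ has more than one vertex in its branch set. Theorem 4 is proved. ∎

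## 6. Self-minors and ubiquity

**Proof of Theorem 1.** A countable graph with a $K_\omega$ minor is clearly a proper minor of itself. So assume $G$ has no $K_\omega$ minor.

Suppose $G-X$ has infinitely many finite components for some finite $X$. Colour their vertices by their neighbourhoods in $X$. The Graph Minor Theorem gives an infinite increasing sequence of these components. Embed each in the next and fix everything else. This is a proper self-model, as in [10]. So assume there is no such $X$.

Call an infinite connected set with finite neighbourhood a *region*. Deleting a vertex from a region leaves an infinite component, which is a region adjacent to that vertex. Iterating, we see that every region contains a ray. Some component of $G$ is a region, so $G$ has an end. By hypothesis it has an isolated one.

Let $C$ be a region in which this is the only end. For each finite $X$, the graph $G[C]-X$ has one infinite component and finitely many other vertices. Hence any two vertices of infinite degree in $G[C]$ are joined by a path whose interior avoids any given finite set. If there were infinitely many such vertices, we could greedily construct a subdivision of $K_\omega$. So there are finitely many.

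Delete them, and let $H$ be the remaining infinite component. It is one-ended and has finite neighbourhood in $G$. Colour each vertex of $H$ by its set of neighbours outside $H$. Theorem 4, with $m=n=0$, gives a model of $H[B_0]$ in itself with $s\in M(s)$ for all $s\in S_0$. Extend it by the identity to $G$. Some branch set has more than one vertex, so this model is proper.

For the last sentence of the theorem, suppose $G$ has ends but none is isolated. Then every region containing a ray contains two disjoint regions containing rays, which can be chosen to avoid any given finite set. Repeated splitting yields $2^{\aleph_0}$ ends. ∎

For an edge $e$ of a rooted tree-decomposition, let $S(e)$ be its adhesion set, and let $B(e)$ be the union of the parts beyond $e$. The decomposition is *extensive* [5] if:

- the tree is locally finite, the parts are finite, and each vertex lies in finitely many parts;
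- for each $e$ there are disjoint rays $P_s$ starting at the vertices $s\in S(e)$ with the following property. For edges $e'$ arbitrarily far along some ray of the tree beyond $e$, each $P_s$ meets $S(e')$, and $G[B(e)]$ has a model in $G[B(e')]$ with $P_s\cap S(e')\subseteq M(s)$ for all $s$.

By [5, Theorem 1.5], every connected locally finite graph with an extensive tree-decomposition is ubiquitous.

**Proof of Theorem 2.** If $K_\omega\preceq G$, then any graph containing a $G$-minor contains infinitely many disjoint ones. So assume $K_\omega\not\preceq G$. Delete a finite set $X$ so that each infinite component is one-ended. Apply Theorem 4 to each such component, discarding initial separations so that $B_0$ has no neighbour in $X$.

Use the sets $B_n\cap A_{n+1}$ of each component as the parts along a ray. Join these rays to a root part consisting of $X$, the finite components and the sets $A_0$. By Theorem 4 this tree-decomposition is extensive. ∎

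## 7. Proof of Theorem 3

A model between graphs with *marked* vertices is *marked* if the branch set of each marked vertex contains a marked vertex. We use two elementary facts, both in [10].

**Cones.** Let $G^+$ be $G$ with a new vertex joined to all others, the new vertex being marked if marks are present. Then $G^+\preceq G'^+$ if and only if $G\preceq G'$, and the same holds for marked models. For nonempty $G$, the graph $G^{++}$ is 2-connected.

**Blocks.** A model of a 2-connected graph in $G'$ restricts to a model in a single block of $G'$. We say that the graph is *sent to* that block.

The next lemma lets us encode marks.

**Lemma 7.1.** *Let $\mathcal G$ be a countable set of countable 2-connected graphs with no $K_\omega$ minor. There is a countable graph $D$ with the following property. For $G\in\mathcal G$ and $X\subseteq V(G)$ with $|X|\ge3$, form $G_X$ by attaching a copy of $D$ at each vertex of $X$. If $G_X\preceq G'_{X'}$, then $(G,X)$ has a marked model in $(G',X')$.*

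*Proof.* For a tree $T\subseteq\omega^{<\omega}$ let $\Gamma(T)$ be its comparability graph. The set of $T$ for which $\Gamma(T)$ is a minor of a member of $\mathcal G$ is analytic, and it contains only well-founded trees. The well-founded trees do not form an analytic set [11], so it omits some well-founded $T$. Put $D=\Gamma(T)^{++}$. This graph is rayless, 2-connected, and a minor of no member of $\mathcal G$.

The graph $D$ does not contain two disjoint models of itself. Otherwise every model of $D$ would contain arbitrarily many disjoint ones, and so one avoiding any given finite set. We could then choose nested models, joining each to the next by a path within it that all later-but-one models avoid. The union of these paths would be infinite, connected and locally finite, and so would contain a ray.

Now consider a model of $G_X$ in $G'_{X'}$. Each copy of $D$ is sent to a copy of $D$. Suppose $G$ is also sent to a copy $D'$. At most one branch set contains the attachment vertex of $D'$. So at least two of the copies attached to $G$ are modelled entirely within $D'$, which is impossible. Hence $G$ is sent to $G'$. The branch set of each $x\in X$ meets both $G'$ and a copy of $D$, and so contains a vertex of $X'$. ∎

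The implications (1)⇒(2), (6)⇒(5) and (5)⇒(4) are immediate. We prove five more.

**(2)⇒(3).** This follows the idea of Oporowski's example [12]. Given an infinite antichain, use cones to make its members 2-connected. Glue them in a tree-like fashion into a countable graph in which each vertex lies in exactly two blocks and all blocks are distinct members of the antichain. A self-model sends each block to itself. So $M(v)$ meets both blocks at $v$, and hence contains $v$. Thus the model is the identity.

**(4)⇒(3).** Given an infinite antichain, make its members $G_i$ connected by taking cones. The disjoint unions $\bigsqcup_{i\ge n}G_i$ form a strictly descending chain.

**(3)⇒(5).** We must exclude a strictly descending chain $G_0\succ G_1\succ\cdots$. Its members are infinite. After dropping the first member and taking cones, we may assume that they are 2-connected and have no $K_\omega$ minor. Mark $n+3$ vertices of $G_n$. A marked model of $G_n$ in $G_m$ requires $n\ge m$ because of the graphs, and $n\le m$ because of the marks. Lemma 7.1 therefore gives an infinite antichain.

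**(5)⇒(1).** Let $G$ be countably infinite. We may assume that it has no $K_\omega$ minor. Let $X_n$ consist of all but $n$ vertices of $G$. Apply Lemma 7.1 to $G^{++}$, marking $X_n$ and the two new vertices. By (5) and the fact about cones, there are $n<m$ and a marked model of $(G,X_n)$ in $(G,X_m)$. No automorphism maps $X_n$ into $X_m$, so this model is proper.

**(5)⇒(6).** We encode iterated sets by trees, much as in [10]. If (6) fails, there is a locally constant map $f$ from the infinite increasing sequences of natural numbers to the countable graphs such that always

$$f(x_0,x_1,\dots)\not\preceq f(x_1,x_2,\dots).$$

We may assume that its values are 2-connected. Call a nonempty finite increasing sequence $s$ *decided* if $f$ is constant on its extensions. In that case let $G_s$ be this value, with any root. Otherwise form $G_s$ by joining a new root to the roots of two copies of each $G_{s^\frown n}$. This recursion is well-founded because $f$ is locally constant.

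By (5), $G_{(x_0)}\preceq G_{(x_1)}$ for some $x_0<x_1$. Suppose $G_s\preceq G_t$, where $s=(x_0,\dots,x_i)$ and $t=(x_1,\dots,x_{i+1})$. We claim that $G_{s^\frown x_{i+1}}\preceq G_{t^\frown n}$ for some $n$.

- If $t$ is decided, any $n>x_{i+1}$ works.
- If only $s$ is decided, then $G_s$ is sent to a block of $G_t$, and this block lies in some $G_{t^\frown n}$.
- If neither is decided, one of the two copies of $G_{s^\frown x_{i+1}}$ has a model avoiding the root of $G_t$, and so lying in some $G_{t^\frown n}$.

Put $x_{i+2}=n$ and continue. Eventually both sequences are decided, contradicting the choice of $f$. ∎
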